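# Roughness of minimal surfaces in first-passage percolation at arbitrary disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimal cuts in $\mathbb Z^D$ with i.i.d. capacities in any interval $[a,b]\subset(0,\infty)$. These are the ground-state domain walls of the random-bond Ising ferromagnet. In every direction in which the surface tension is curved, the surface anchored on a hyperplane in a box of size $L$ has width at most $L^{(5-D)_+/4+o(1)}$. Such directions exist for every weight distribution. In these directions the roughness exponent therefore vanishes for $D\ge5$, however strong the disorder, and for non-degenerate weights the energy has variance $L^{D-1-o(1)}$. Conversely, for $D\le4$ and non-degenerate weights, the surface anchored on a typical hyperplane has mean height at least of order $L^{(5-D)/5}$.

## 1. Introduction

Let $D\ge2$ and $d=D-1$. Give the edges of $\mathbb Z^D$ i.i.d. weights $t_e\in[a,b]$, where $a>0$ is the minimum of their support. For $S\subset\mathbb Z^D$, let $\partial S$ be the set of oriented edges $(x,y)$ with $x\in S$ and $y\notin S$.

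Fix a finite set $\Lambda$ and a half-space $\{p\cdot x\le r\}$ with $|p|=1$. A *minimal set* agrees with the half-space outside $\Lambda$ and, subject to this, minimizes
$$\mathcal E(S)=\sum_{e\in\partial S}t_e ,$$
where only edges touching $\Lambda$ are counted. The plaquettes dual to $\partial S$ form the minimal surface.

The basic question is how far this surface wanders when $\Lambda$ has size $L$. The prediction [HH, F] is $L^\xi$, with critical dimension $D=5$. Numerically, $\xi\approx0.41$ for $D=3$ and $\xi\approx0.22$ for $D=4$ (see [DEHP]).

### Previous results

* Dembin and Garban [DG] treated two-valued weights. For the free minimal cut in a cylinder of height a large multiple of $L$, they bounded the variance above by $CL^{D-1}/\log L$ and, under (ND) below, from below by $cL^{D-2}$. Their bound on the width is $O(L)$. They asked for the variance exponent, and whether anchored surfaces fail to be superconcentrated in high dimension.
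* Bassan, Gilboa and Peled [BGP] proved localization for $D\ge4$ in a coordinate direction, for *sufficiently concentrated* weights. This settles a version of the last question at weak disorder.
* For a solid-on-solid approximation, Bovier and Külske proved localization at weak disorder for $D\ge4$ [BK1] and a qualitative form of delocalization for $D=3$ [BK2].
* Dembin, Elboim, Hadas and Peled [DEHP] studied a *harmonic* model. They proved $(5-D)/5\le\xi\le(5-D)/4$ for $D\le4$, sub-power-law fluctuations for $D=5$, and localization for $D\ge6$. Their proofs use a quadratic elastic energy and invariance of the disorder under arbitrary vertical shifts of columns. Minimal cuts have neither property.
* For $D=2$ the surface is a geodesic. Newman and Piza [NP] proved $\xi\le3/4$ in curved directions. Licea, Newman and Piza [LNP] proved the lower bound $3/5$ for a modified exponent. The recent power-saving variance bounds [BSS, AB] also concern paths.

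For minimal cuts with $D\ge3$, I know of no earlier power-law lower bound on the height, and no power-saving upper bound at general disorder.

### New results

Let $\nu$ be the surface tension, or flow constant, which is a norm on $\mathbb R^D$ (Section 2). For a unit vector $p$ and $0<\delta\le1$, put
$$Q_\delta=\{q\perp p:\ \nu(p+q)+\nu(p-q)-2\nu(p)\le\delta\}.$$
Call $p$ *curved* if $Q_\delta$ has diameter $O(\sqrt\delta)$.

Curved directions always exist. If $p$ minimizes $\nu$ on the sphere, then $\nu(p+q)\ge\nu(p)\sqrt{1+|q|^2}$. More generally, the normal at any boundary point of the Wulff crystal $\{x:x\cdot w\le\nu(w)\ \forall w\}$ that has an inner tangent ball is curved. Almost every boundary point has such a ball [M].

**Theorem 1 (upper bound).** Suppose that the $d$-dimensional volume satisfies $|Q_\delta|\le C_0\delta^\gamma$ for all $\delta\le1$, where $\gamma\ge0$. Let $\zeta>(1-\gamma/2)_+$. There is $c>0$ such that, for all large $L$ and each $r$, the following holds with probability at least $1-\exp(-L^c)$. For every $\Lambda\subset[-L,L]^D$, every minimal set agrees with $\{p\cdot x\le r\}$ outside the slab $\{|p\cdot x-r|\le L^\zeta\}$.

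In a curved direction one can take $\gamma=d/2$, and hence **any $\zeta>(5-D)_+/4$**.

The lower bounds use the condition
$$\mathbb P(t_e>a)>p_c(\mathbb Z^D),\tag{ND}$$
where $p_c$ is the bond percolation threshold. It holds for every continuous law.

**Theorem 2 (lower bound).** Let $D\in\{2,3,4\}$ and assume (ND). Let $p$ be uniform on the sphere and $r$ uniform in $[-L/10,L/10]$, independent of each other and of the weights. Let $\Lambda=[-L,L]^D\cap\mathbb Z^D$. Then for every $s>0$,
$$\limsup_{L\to\infty}\mathbb P\Big(\text{some minimal set has } L^{-d}\,\big|S\,\triangle\,\{p\cdot x\le r\}\big|\le sL^{(5-D)/5}\Big)\le Cs^{1/4}.$$

**Corollary 3 (energy fluctuations).** Assume (ND) and let $p$ be curved. Let $\tau_L$ be the minimal energy in $[-L,L]^D$ with $r=0$. Then
$$L^{D-1-(5-D)_+/4-o(1)}\le\operatorname{Var}\tau_L\le CL^{D-1}.$$
In particular, the variance exponent equals $D-1$ for $D\ge5$.

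| | $D=3$ | $D=4$ | $D\ge5$ |
|---|---|---|---|
| curved directions | $\xi\le1/2$ | $\xi\le1/4$ | $\xi=0$ |
| typical directions | $\xi\ge2/5$ | $\xi\ge1/5$ | |

**Scope.** I do not prove that typical directions are curved, so the two rows are not known to concern the same directions. The coordinate direction is covered conditionally: if $\nu(e_D+se_1)-\nu(e_D)\ge c|s|^m$ for small $s$, then lattice symmetry gives $\gamma=d/m$. The bound $L^{o(1)}$ does not give bounded fluctuations, and Corollary 3 does not exclude a logarithmic gain in the variance.

**Method.** Curvature of $\nu$ is hard to use at a finite scale. Gluing two surfaces at height difference $h$ costs $hL^{d-1}$, far more than the elastic energy $h^2L^{d-2}$ that we need to detect. We avoid this kind of gluing. Concentration lets us reproduce the coarse shape of a nearly minimal surface at every location. Averaging the copies gives a random metric, whose distance functions are cheap competitors for tilted slopes. Curvature restricts such competitors. The argument needs a volume lower bound for minimal sets, which is proved by the same induction.

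Curved directions are used as in [NP]. The volume estimates follow De Giorgi's method, as does the theory of plane-like minimizers [CL]. Theorem 2 makes the Flory argument rigorous, with convexity in the slope replacing the exact symmetry of [DEHP].

## 2. Preliminaries

Constants $c,C$ may depend on $D$, the weight law and the fixed parameters. Minimizers are chosen measurably. We use submodularity,
$$\mathcal E(S\cup T)+\mathcal E(S\cap T)\le\mathcal E(S)+\mathcal E(T),$$
and the coarea formula $\sum_e t_e|\nabla_eu|=\int\mathcal E(\{u\le s\})\,ds$. A set $S$ is *stable in $G$* if removing a finite subset of $S\cap G$ never lowers its energy.

We quote two results, both for bounded nonnegative i.i.d. weights.

**Surface tension [RT].** Let $A\perp p$ be a $d$-dimensional cube of side $L$. In the cylinder over $A$ of half-height $h$, let $\tau(A,h)$ be the least weight of a cut between the upper and lower halves of the boundary. Then $\mathbb E\tau(A,h)/L^d\to\nu(p)$ as $A$ is dilated and $h\to\infty$. Moreover $\mathbb E\tau(A,h)\ge\nu(p)L^d-CL^{d-1}$, and $\nu(p)>0$ if $\mathbb P(t_e>0)>p_c$. We extend $\nu$ homogeneously.

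**Concentration [T].** If $m(t)$ is the minimum of a deterministic family of forms $\sum_e x_et_e$, each with $\sum_e x_e^2\le M$, then
$$\mathbb P(|m-\mathbb Em|\ge s)\le Ce^{-cs^2/M}.\tag{1}$$

### Stationary fields

Add to the probability space independent uniform labels on the vertices. A *stationary* field is a translation-covariant function of the weights and labels. For a random function $\chi$, write $\chi_y$ for its translate by $y$, computed in the environment seen from $y$. Define
$$\nu_h(w)=\min\Big\{\mathbb E\sum_{i=1}^Dt_{0,e_i}\,|w_i+\psi(e_i)-\psi(0)|:\ \psi\text{ stationary},\ |\psi|\le h\Big\}.$$
The minimum is attained by weak compactness. By Jensen's inequality, it is attained by a function of the weights alone.

**Lemma 4.** $\nu_h\downarrow\nu$ as $h\to\infty$. In particular $\nu$ is convex.

*Proof.* By scaling, take $|w|=1$. Let $u=w\cdot x+\psi$ be optimal for $\nu_h$. For $|s|\le K$, the boundary of $\{u\le s\}$ lies in $\{|w\cdot x|\le K+h+1\}$. After adding $o(L^d)$ edges, it is a cut for $\tau(A,\sqrt L)$. Integrating over $s$ and letting $L\to\infty$ gives $2K\nu(w)\le(2K+2h+C)\nu_h(w)$. Letting $K\to\infty$ gives $\nu\le\nu_h$.

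Conversely, let $S$ be a minimal set in that cylinder, with half-space $S^0$. Put $\psi=L^{-d}\sum_y(1_{S^0}-1_S)_y$, a bounded stationary field. The increments of $1_{S^0}$ along the $e_i$-edges touching the cylinder sum to $-(w_i+o(1))L^d$. By the triangle inequality, the value of $\psi$ in the variational problem is at most $L^{-d}\,\mathbb E\mathcal E(S)+o(1)=\nu(w)+o(1)$. ∎

This proof also applies when weights may vanish.

### Residual costs

Fix $p$. By Lemma 4, $\nu(p)$ is the distance from $p$ to the gradients of bounded stationary fields, in the norm $\mathbb E\sum_it_{0,e_i}|F_i|$. The Hahn–Banach theorem gives a stationary, antisymmetric, divergence-free flow $\sigma$ with $|\sigma(x,y)|\le t_{xy}$, whose mean $\bar\sigma$ satisfies $\bar\sigma\cdot p=\nu(p)$. Averaging over the labels, we take $\sigma$ to depend only on the weights. Put
$$t^\sigma(x,y)=t_{xy}-\sigma(x,y)\ge0.$$
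The flux out of a finite set is zero. Hence, for finite $F\subset T$,
$$\mathcal E(T)-\mathcal E(T\setminus F)=\sum_{x\in F,\ y\notin T}t^\sigma(x,y)-\sum_{x\in T\setminus F,\ y\in F}t^\sigma(x,y).\tag{2}$$

A *length field* is a stationary function $\ell\ge0$ on oriented edges. Its cost is
$$\operatorname{cost}(\ell)=\mathbb E\sum_{y\sim0}t^\sigma(0,y)\,\ell(0,y).$$
Write $\nabla^+u(x,y)=(u(y)-u(x))_+$ and $\operatorname{cost}(u)=\operatorname{cost}(\nabla^+u)$. If $u=w\cdot x+\psi$ with $\psi$ bounded and stationary, then $\operatorname{cost}(u)$ is the energy of $u$ per site minus $\bar\sigma\cdot w$. So the least cost with $|\psi|\le h$ is
$$N_h(w)=\nu_h(w)-\bar\sigma\cdot w\ \ \downarrow\ \ N(w)=\nu(w)-\bar\sigma\cdot w .$$
The function $N$ is convex and nonnegative, $N(p)=0$, and $Q_\delta=\{q\perp p:N(p+q)+N(p-q)\le\delta\}$.

**Lemma 5.** Suppose that, almost surely, every path with displacement $v$ has $\ell$-length at least $w\cdot v-2h$. Then $N_h(w)\le\operatorname{cost}(\ell)$.

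*Proof.* Let $u(y)=h+\inf(w\cdot x+\ell(\Gamma))$, where the infimum is over all $x$ and all paths $\Gamma$ from $x$ to $y$. Then $u(y)-w\cdot y$ is stationary and bounded by $h$, and $\nabla^+u\le\ell$. ∎

The next lemma is a quantitative form of the fact that sums of non-flat continua have interior points [BJJ].

**Lemma 6.** Let $\Gamma=-\Gamma\subset\mathbb R^d$ be compact and path-connected. Suppose it contains $0$ and spans $\mathbb R^d$. Then every point of $\operatorname{conv}\Gamma$ is a sum of $n=d(2d+2)$ points of $\Gamma$.

*Proof.* Choose $v_1,\dots,v_d\in\Gamma$ maximizing $|\det(v_1,\dots,v_d)|$ and use them as a basis. By Cramer's rule, $\Gamma\subset[-1,1]^d$. Take paths $f_i:[0,1]\to\Gamma$ from $0$ to $v_i$, and extend them to $\mathbb R$ by $f_i(s+1)=f_i(s)+v_i$.

The map $\Phi(s)=\sum_if_i(s_i)$ satisfies $|\Phi(s)-s|_\infty\le2d$. For $x\in[-1,1]^d$, Brouwer's theorem applied to $s\mapsto x+s-\Phi(s)$ gives $s\in[-2d-1,2d+1]^d$ with $\Phi(s)=x$. Each $f_i(s_i)$ is a sum of $2d+2$ points of $\Gamma$. ∎

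## 3. Proof of Theorem 1

### 3.1 The induction

Let $B_\delta\subset p^\perp$ be the polar body of $Q_\delta$, and let $\|x\|_\delta=\max_{q\in Q_\delta}q\cdot x$. The set $Q_1$ is a bounded neighbourhood of $0$ in $p^\perp$. By convexity,
$$B_{\delta'}\subset B_\delta\subset(\delta'/\delta)B_{\delta'}\qquad(\delta\le\delta').$$
By John's theorem, $|B_\delta|\ge c/|Q_\delta|\ge c\delta^{-\gamma}$.

Fix $\beta_*>0$ such that $\alpha:=d/2-\beta_*(1-\gamma/2)_+>0$. Then
$$(H^d|B_\delta|)^{-1/2}\le C\delta H^{-\alpha}\qquad\text{for }H^{-\beta_*}\le\delta\le1.\tag{3}$$
This says that, over the region $HB_\delta$, the random fluctuations per unit area are much smaller than $\delta$. Fix $\varepsilon\le\alpha/(10D)$ with $\beta_*/\varepsilon$ a positive integer.

The height $H$ is the large parameter. Write $X\preceq Y$ if $X\le(\log H)^CY$ for large $H$. A *scale* is a function $h(H)$ with $H\preceq h\preceq H$. Constants never depend on $\delta$ or on the tilt $q$ introduced next.

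Given $q\in Q_1$, put
$$z(x)=(p+q)\cdot x,\qquad P_\delta(r)=\{x:\|x\|_\delta\le r,\ |z(x)|\le r\}.$$
The body $P_\delta(r)$ has volume $2r^D|B_\delta|$ and contains a Euclidean ball of radius $cr$. By John's theorem, there is a parallelepiped $K$ that contains a translate of $P_\delta(cr)$ and satisfies $K-K\subset P_\delta(r)$. Tile space by translates of $K$, called *$(\delta,r)$-tiles*. For large $r$, a tile has $\asymp r^D|B_\delta|$ lattice points, and a fraction $O(1/r)$ of them have a neighbour outside it.

We define three properties. Each asserts that there is $\theta\in(0,1]$ for which the statement holds for all large $H$, uniformly in $\delta\in[H^{-\beta},1]$ and $q\in\theta Q_\delta$. The last two are required for every $k\ge0$, with some $A=A(k)$ and $c=c(k)>0$, where
$$\eta=(\log H)^{-k},\qquad\lambda=(\log H)^A.$$

* **Flat$(\beta)$.** $N_H(p+q)\le2\delta$.
* **Cont$(\beta)$.** If $\psi$ is stationary, $|\psi|\le H$ and $\operatorname{cost}(z+\psi)\le3\delta$, then $\mathbb E|\psi(v)-\psi(0)|\le\eta H$ for all lattice points $v\in P_\delta(H/\lambda)$.
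* **Vol$(\beta)$.** Let $W=\{\|x\|_\delta\le\lambda H,\ z\ge-\eta H\}$. With probability at least $1-\exp(-H^c)$, every set $S\ni0$ that is stable in $W$ and has $S\cap W\subset\{z\le H\}$ satisfies $|S\cap W|\ge H^D|B_\delta|/\lambda$.

The statements remain true if $A$ is increased or $\theta$ is decreased. By the symmetries of the weights, Vol can be applied at any vertex, and also upside down.

**Lemma 7.** Cont$(0)$ and Vol$(0)$ hold.

*Proof.* Here $\delta=1$. A cost at most $3$ implies bounded energy per site, so $\mathbb E|\psi(v)-\psi(0)|\le C|v|$. This gives Cont$(0)$.

For Vol$(0)$, let $V_j=|S\cap[-j,j]^D|$ for $j\le c\eta H$. Stability bounds the edge boundary of $S\cap[-j,j]^D$ by $(1+b/a)(V_{j+1}-V_j)$. The isoperimetric inequality gives $V_j^{d/D}\le C(V_{j+1}-V_j)$. Since $V_0=1$, we get $V_j\ge cj^D$. ∎

In Sections 3.2–3.5 we assume Cont$(\beta)$ and Vol$(\beta)$, where $\beta+\varepsilon\le\beta_*$. We prove Flat$(\beta+2\varepsilon)$, then Cont$(\beta+\varepsilon)$, then Vol$(\beta+\varepsilon)$.

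### 3.2 From average increments to lengths of all paths

**Lemma 8.** For every $k$ there is $A$ such that the following holds for every scale $h\le2H$ and all large $H$. Let $\min(1,H^{-\beta+\varepsilon})\le\delta\le1$ and $q\in\theta Q_\delta$. Let $u=z+\psi$, where $\psi$ is stationary, $|\psi|\le H$, and
$$\mathbb E|\psi(v)-\psi(0)|\le H/\lambda\qquad\text{for all }v\in P_\delta(\lambda h).\tag{4}$$
Put
$$\psi^+=\min\{H,\max(\psi+\eta H,\,H-h)\},\qquad\psi^-=\max\{-H,\min(\psi-\eta H,\,-H+h)\}.$$
Then there is a length field $\ell$ with $\operatorname{cost}(\ell)\le\operatorname{cost}(u)+\delta H^{-4\varepsilon}$ such that, almost surely, every path with displacement $v$ has length at least
$$\mathbb E\big(z(v)+\psi^-(v)-\psi^+(0)\big)_+-\eta h.\tag{5}$$

It is important that $A$ does not depend on the scale $h$.

*Proof.* Apply Vol$(\beta)$ at height $h$ with exponent $k+1$. We obtain a power $\lambda_0$ of $\log H$, whose exponent depends only on $k$, such that the following holds at each vertex $x$ with probability at least $1-\exp(-H^c)$.

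> $(*)$ Let $W_x=x+\{\|\cdot\|_\delta\le\lambda_0h,\ z\le\eta h/8\}$. Every set $S\ni x$ that is stable in $W_x$ and lies in $\{z\ge z(x)-h\}$ has at least $V_0:=h^D|B_\delta|/\lambda_0$ points in $W_x$. The same holds upside down.

Put $\lambda_1=\lambda_0(\log H)^{k+1}$, $\lambda=\lambda_0\lambda_1^D(\log H)^{2k+1}$ and $h'=\eta H/4$. We work in a cube of side $R$, and will let $R\to\infty$.

*Patterns.* Consider the $(\delta,\lambda_1h)$-tiles contained in the cube. Give a tile $K$ a mark $\mu_K\in h'\mathbb Z$ such that $|\psi-\mu_K|>h'$ at fewer than $V_0$ of its points, if such a mark exists. Call these points *exceptional*. The collection $\mu$ of marks is the *pattern* of $u$. The logarithm of the number of possible patterns is $\preceq R^D/(H^D|B_\delta|)$.

Call $x$ *deep* if $x+P_\delta(2\lambda_0h)$ lies in its tile. Call $x$ *regular* if it is a deep, non-exceptional point of a marked tile. The non-deep and exceptional points form a fraction at most $C\lambda_0/\lambda_1$ of a tile.

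To mark $K$, try the multiple of $h'$ nearest to the value of $\psi$ at a fixed point of $K$. By (4) and Markov's inequality, this fails with probability at most $8|K|/(\eta\lambda V_0)$. By the choice of $\lambda_1$ and $\lambda$, the expected fraction of irregular points is therefore at most $\eta/2$.

*Reproducing a pattern.* Let $\mathcal C_\mu$ be the compact set of functions $z+\tilde\psi$ on the cube such that $|\tilde\psi|\le H$ and, in each marked tile, $|\tilde\psi-\mu_K|>h'$ at fewer than $V_0$ points. Let $m_\mu(t)$ be the minimum of $\sum t_e|\nabla_e\tilde u|$ over $\mathcal C_\mu$, attained at $\tilde u_\mu$.

Comparison with a function $\tilde\psi$ that is constant on tiles gives $\sum|\nabla\tilde u_\mu|\preceq R^D$. Hence $\sum|\nabla\tilde u_\mu|^2\preceq HR^D$. By (1) and the count of patterns,
$$\mathbb E\max_\mu|m_\mu-\mathbb Em_\mu|\preceq R^D(H^d|B_\delta|)^{-1/2}.$$
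The function $u$ belongs to the class of its own pattern. Writing $\mathbb P(\mu)$ for the law of that pattern and using (3), we obtain
$$\sum_\mu\mathbb P(\mu)\,\mathbb Em_\mu\le\mathbb E\sum_e t_e|\nabla_eu|+\tfrac12R^D\delta H^{-4\varepsilon}.\tag{6}$$

*Pointwise bounds.* At a deep point of a marked tile $K$, put
$$g_\mu^+=\min\{H,\max(\mu_K+2h',H-h)\},\qquad g_\mu^-=\max\{-H,\min(\mu_K-2h',-H+h)\}.$$
Elsewhere put $g^\pm_\mu=\pm H$. We claim that $g_\mu^-\le\tilde u_\mu-z\le g_\mu^+$ at every $x$ where $(*)$ holds. By symmetry it suffices to prove the upper bound.

Suppose it fails at $x$, which is then deep in a marked tile $K$. Put
$$s=z(x)+\max(\mu_K+2h',H-h),\qquad S=\{\tilde u_\mu>s\}.$$
Then $x\in S\subset\{z\ge z(x)-h\}$, so $S\cap W_x$ and its neighbours lie in $K$. Every $y\in S\cap W_x$ satisfies
$$\tilde u_\mu(y)-z(y)>s-z(y)\ge\mu_K+h'\ge-H.$$
Thus $|S\cap W_x|<V_0$. Also, lowering $\tilde u_\mu$ to $s$ on any subset of $S\cap W_x$ keeps it in $\mathcal C_\mu$.

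By $(*)$, $S$ is not stable in $W_x$. Choose $F\subset S\cap W_x$ minimizing the energy of $T=S\setminus F$, and lower $\tilde u_\mu$ to $s$ on $F$. Superlevel sets below level $s$ do not change. For $s'\ge s$, the set $S'=\{\tilde u_\mu>s'\}$ becomes $S'\cap T$. Since $T\subset S'\cup T\subset S$, we have $\mathcal E(S'\cup T)\ge\mathcal E(T)$. Submodularity gives $\mathcal E(S'\cap T)\le\mathcal E(S')$. The inequality is strict for $s'$ close to $s$, where $S'=S$. By the coarea formula this contradicts the minimality of $\tilde u_\mu$, and the claim follows.

Let $\hat u_\mu$ be $\tilde u_\mu$ truncated to $[z+g_\mu^-,z+g_\mu^+]$. By the claim, truncation raises the expected energy by at most $CHR^D\exp(-H^c)$.

*Averaging.* Extend $\nabla^+\hat u_\mu$ by zero outside the cube, and define the length field
$$\ell_R=R^{-D}\sum_\mu\mathbb P(\mu)\sum_{y\in\mathbb Z^D}(\nabla^+\hat u_\mu)_y .$$
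Since $\sigma$ is divergence-free, $\sum\sigma\,\nabla(\hat u_\mu-z)=O(HR^{D-1})$. So (6) gives $\limsup_R\operatorname{cost}(\ell_R)\le\operatorname{cost}(u)+\delta H^{-4\varepsilon}$.

A path in the cube from $x$ to $x+v$ has $\nabla^+\hat u_\mu$-length at least $(z(v)+g_\mu^-(x+v)-g_\mu^+(x))_+$, *in every environment*. Now let $\mu$ be the pattern of $u$. Then $g_\mu^+\le\psi^+$ and $g_\mu^-\ge\psi^-$ at regular points, and both inequalities hold up to an error $h$ at all points. Average over $\mu$ and $x$. Each fixed path then has $\ell_R$-length at least (5), up to $o(1)$ as $R\to\infty$.

The fields $\ell_R$ are uniformly bounded. Any weak-* limit point has both required properties. ∎

### 3.3 Proof of Flat$(\beta+2\varepsilon)$

Fix $\delta\ge H^{-\beta-2\varepsilon}$ and $q\in\theta Q_\delta$. The function $f(M)=N_M(p+q)$ decreases to $N(p+q)\le\delta$.

Suppose that $M\ge H$ and $f(M)\le2\delta$, and let $z+\psi$ be optimal for $f(M)$. Put $\delta_0=\min(1,\delta M^{3\varepsilon})$. We apply Lemma 8 at height $M$ and level $\delta_0$, with $k=1$. By Cont$(\beta)$, hypothesis (4) holds with $h=M(\log M)^{-A'}$ for a fixed $A'\ge1$.

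If $\psi\le0$, then $\psi^+=M-h$. If $\psi\ge0$, then $\psi^-=-M+h$. In both cases $\psi^+-\psi^-\le2M-h$, so (5) is at least $z(v)-2M+h/2$. Lemma 5 gives
$$f(M-h/4)\le f(M)+\delta M^{-\varepsilon}.$$

Start from $M$ so large that $f(M)\le3\delta/2$, and iterate until $M<H$. The range $[2^i,2^{i+1}]$ takes $O(i^{A'})$ steps. The errors sum to at most
$$C\delta\sum_{2^i\ge H/2}i^{A'}2^{-i\varepsilon}\le\delta/2 .$$
So the condition $f(M)\le2\delta$ persists throughout, and $f(H)\le2\delta$. ∎

In the next two steps,
$$\delta\ge H^{-\beta-\varepsilon},\qquad\delta_0=\min(1,\delta H^{3\varepsilon}).$$
With any scale in place of $H$, we may use Flat at level $\delta$, and Cont$(\beta)$, Vol$(\beta)$ and Lemma 8 at level $\delta_0$.

### 3.4 Proof of Cont$(\beta+\varepsilon)$

Let $|\psi|\le H$ and $\operatorname{cost}(z+\psi)\le3\delta$. The function $\rho(v)=\mathbb E|\psi(v)-\psi(0)|$ is even and subadditive. By stationarity, $\mathbb E(\psi(v)-\psi(0))_+=\rho(v)/2$. Given $k$, put $m=\eta H/(n+1)$, with $n$ from Lemma 6.

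*A length field that detects $\rho$.* Take $A$ from Lemma 8 for the exponent $k+1$, and enlarge it so that $H/\lambda\le m/100$. By Cont$(\beta)$, there is a scale $r_0\le H$ such that
$$\rho\le H/\lambda\quad\text{on }P_{\delta_0}(r_0).\tag{7}$$
Let $\kappa=r_0/(4\lambda H)$. By Flat, there is $u_0=z+\psi_0$ with $|\psi_0|\le\kappa H/(2\lambda)$ and $\operatorname{cost}(u_0)\le2\delta$.

Put $\psi'=\kappa\psi+(1-\kappa)\psi_0$ and $H'=2\kappa H$. Then $|\psi'|\le H'$ and $\operatorname{cost}(z+\psi')\le3\delta$. By (7), $\psi'$ satisfies (4) at height $H'$ and level $\delta_0$, with $h=2H'$. Lemma 8 gives $\ell$ with $\operatorname{cost}(\ell)\le4\delta$ such that every path with displacement $v$ has length at least
$$\tfrac12\kappa\rho(v)-|z(v)|-\kappa H/\lambda-4H'(\log H')^{-k-1}\ \ge\ \tfrac12\kappa\rho(v)-|z(v)|-s,\tag{8}$$
where $s=\kappa m/8$ is a scale.

*Comparison with $\nu$.* Let $Z$ be the connected component of $0$ in
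$$\{v\in\mathbb Z^D:\rho(v)\le m,\ |z(v)|\le s\}.$$
It is symmetric. We claim that
$$w\perp p,\quad\sup_{v\in Z}|w\cdot v|\le s/2\quad\Longrightarrow\quad w\in74\,Q_\delta.\tag{9}$$
The sets $Q_\delta$ are uniformly bounded and $s$ is large, so by scaling $w$ we may assume $|w|\le s/2$.

Cut an arbitrary path into pieces, ending each piece when its displacement first leaves $Z$. A completed piece has displacement $v$ with $|w\cdot v|\le s$ and $|z(v)|\le2s$. There are three cases.

* If $z(v)<-s$, then $z(v)+w\cdot v\le0$.
* If $z(v)>s$, then the piece has $\nabla^+u_0$-length at least $s/2$.
* Otherwise $\rho(v)>m$, and by (8) the piece has $\ell$-length at least $s$.

In each case its length for $6(\ell+\nabla^+u_0)$ is at least $(p+q+w)\cdot v$. The last, incomplete piece loses at most $3s$. Lemma 5, applied to $\pm w$, gives $N(p+q\pm w)\le36\delta$. Since $N(p-q)\le\delta$, convexity gives $N(p+w/2)+N(p-w/2)\le37\delta$. This proves (9).

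*Conclusion.* Let $\pi$ be the orthogonal projection onto $p^\perp$. By (9) and the bipolar theorem, the closed convex hull of $\pi Z$ contains $(s/148)B_\delta$. So some finite, connected, symmetric $Z'\subset Z$ containing $0$ has $\operatorname{conv}\pi Z'\supset(s/200)B_\delta$. Apply Lemma 6 to the projection of the union of the edges of $Z'$.

For each lattice point $v\in P_\delta(s/200)$ we obtain $v_1,\dots,v_n\in Z$ such that $v'=v-\sum v_i$ has $|\pi v'|\le n$. Also $|z(v')|\le(n+1)s\le r_0$, so $v'\in P_{\delta_0}(r_0)$. By subadditivity and (7),
$$\rho(v)\le nm+H/\lambda\le\eta H.$$
Since $s$ is a scale, this is Cont$(\beta+\varepsilon)$. ∎

### 3.5 Proof of Vol$(\beta+\varepsilon)$

Let $q\in(\theta/2)Q_\delta$. Given $k$, put $J=\lfloor(\log H)^2\rfloor$ and $h=\eta H/J$.

By John's theorem, choose $q_1,\dots,q_{2d}\in(\theta/2)Q_\delta$, in opposite pairs, such that $|x|_*=\max_iq_i\cdot x$ satisfies $c\|x\|_\delta\le|x|_*\le\|x\|_\delta$. Put $q_0=0$. Flat gives functions $u_0,\dots,u_{2d}$ of the weights such that $u_i-z-q_i\cdot x$ is stationary and
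$$|u_i(x)-z(x)-q_i\cdot x|\le h/4,\qquad\operatorname{cost}(u_i)\le2\delta.$$
Let $\ell_0=\sum_i\nabla^+u_i$. Its cost is at most $C\delta$.

We use Vol$(\beta)$ at height $2H$ and level $\delta_0$, in the region $W^0=\{\|x\|_{\delta_0}\le\lambda_0H,\ z\ge-h\}$, where $1\le\lambda_0\preceq1$. Put $R=10\lambda_0H$ and
$$W_j=\{|x|_*\le jR,\ z\ge-jh\},\qquad0\le j\le J.$$
Take $A$ so large that $W_J\subset W$. Outside an event of probability $\exp(-H^c)$, this instance of Vol$(\beta)$ holds at every vertex of $W_J\cap\{z\le H\}$. Let $S$ be as in the statement to be proved. Then
$$|S\cap(x+W^0)|\succeq H^D|B_{\delta_0}|\qquad\text{for all }x\in S\cap W_{J-1}.\tag{10}$$

*Step 1: a coarse description of $S$.* The numbers $|S\cap W_j|$ increase and lie between $1$ and $H^C$. So there is $j\le J-4$ with
$$|S\cap W_{j+4}|\le2V,\qquad V:=|S\cap W_j|.$$
Let $U$ be the set of lattice points of the $(\delta_0,h)$-tiles that meet $S\cap W_{j+3}$. Apply (10) at one point of $S\cap W_{j+3}$ in each such tile. The resulting sets lie in $S\cap W_{j+4}$ and in $x+P_{\delta_0}(2\lambda_0H)$, so they overlap $\preceq1$ times. Hence
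$$H^D|B_{\delta_0}|\preceq|U|\preceq V,\qquad|\partial U|\le C|U|/h.\tag{11}$$

Let $m_0$ be the least energy of a set $T$ with $U\setminus W_{j+2}\subset T\subset U$. Every minimizer has $|\partial T|\le(b/a)|\partial U|$. Let $m_1$ be the same minimum under the further conditions $|\partial T|\le(b/a)|\partial U|$ and $|T\cap W_j|\ge V$.

In the actual environment, $m_0=m_1$. Indeed, $S\cap U$ is stable in $W_{j+2}$. So if $T$ attains $m_0$, then by submodularity so does $T\cup(S\cap U)$.

The number of tiles meeting $W_J\cap\{z\le H\}$ is $\preceq H^{3d\varepsilon}$. Apply (1) and a union bound over all triples $(U,j,V)$ for which $m_1$ is defined. Outside an event of probability $\exp(-H^c)$, each $m_0$ and $m_1$ is within $H^{2d\varepsilon}(|U|/h)^{1/2}$ of its mean. By (3) and (11), this deviation is at most $\delta|U|/h$, because $(2d+3)\varepsilon<\alpha$. So the triple associated with $S$ satisfies
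$$\mathbb Em_1\le\mathbb Em_0+2\delta|U|/h.\tag{12}$$

It remains to show that every *deterministic* triple satisfying (11) and (12) has $|U|\succeq H^D|B_\delta|$. Fix such a triple, and let $T$ be the random minimizer for $m_1$.

*Step 2: $T$ has small residual cost.* Let $f$ be the truncation to $[0,1]$ of
$$\frac2h\min\Big\{u_0+(j+\tfrac74)h,\ \ \min_{i\ge1}u_i+(j+\tfrac32)R\Big\}.$$
Since $|z|\le2H$ on $U$, we have $f=1$ on $U\cap W_{j+1}$ and $f=0$ on $U\setminus W_{j+2}$. Also $\nabla^+f\le2\ell_0/h$.

For $0<s<1$, the set $T\setminus\{f>s\}$ is admissible for $m_0$. Apply (2), integrate over $s$, and use (12). Because $U$ is deterministic,
$$\mathbb E\sum_{x\in T\cap W_{j+1},\ y\notin T}t^\sigma(x,y)\le\frac{2|U|}h\operatorname{cost}(\ell_0)+\frac{2\delta|U|}h\le\frac{C\delta|U|}h.\tag{13}$$

*Step 3: a cheap bump.* Define
$$\underline u=\min\Big\{u_0,\ \max\big(u_0-h,\ -(j+\tfrac12)h,\ \max_{i\ge1}u_i-(j+\tfrac12)R\big)\Big\},\qquad\varphi=(u_0-\underline u)1_T.$$
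Then $0\le\varphi\le h$. The function $\varphi$ vanishes outside $T\cap W_{j+1}$ and is at least $h/4$ on $T\cap W_j$. Since $\nabla^+\underline u\le\ell_0$,
$$\nabla^+(u_0-\varphi)(x,y)\le\nabla^+u_0(x,y)+1_{x\in T\cap W_{j+1}}\big(\ell_0(x,y)+h1_{y\notin T}\big).$$
By (13), the last term has total expected $t^\sigma$-weight at most $C\delta|U|$.

*Step 4: scattering the bumps.* Use the labels to declare each vertex active independently with probability $\varrho=c_1/|U|$. Put
$$u=u_0-\max_{y\text{ active}}\varphi_y .$$
Then $u-z$ is stationary and bounded by $H$. For a small constant $c_1\le1/4$, Step 3 gives $\operatorname{cost}(u)\le2\delta+C\varrho\delta|U|\le3\delta$.

Fix $v$. For each $y$, consider the event that

* $y$ is active, $0\in(T\cap W_j)_y$ and $v\notin y+U$;
* no other active $y'$ has $0$ or $v$ in $y'+U$.

These events are disjoint. On each of them, $u_0-u$ is at least $h/4$ at $0$ and vanishes at $v$. The labels are independent of the weights, so
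$$\mathbb E\big|(u-u_0)(v)-(u-u_0)(0)\big|\ge\frac{h\varrho}8\,\mathbb E\,\#\{x\in T\cap W_j:x+v\notin U\}.$$

By (11), $h\varrho V\succeq H$. Apply Cont$(\beta+\varepsilon)$ to $u$ and to $u_0$. It gives a scale $r$ such that the left side is at most $h\varrho V/16$ for all $v\in P_\delta(r)$. Since $|T\cap W_j|\ge V$, each such $v$ satisfies
$$\mathbb E\,\#\{x\in T\cap W_j:x+v\in U\}\ge\tfrac12\,\mathbb E|T\cap W_j|.$$
Summing over $v$ gives $|U|\ge\frac12|P_\delta(r)\cap\mathbb Z^D|\succeq H^D|B_\delta|$. By (11), $|S\cap W|\ge V\succeq H^D|B_\delta|$, as required. ∎

### 3.6 Conclusion

By induction, Vol$(\beta_*)$ holds whenever $\beta_*(1-\gamma/2)_+<d/2$. Since $\zeta>(1-\gamma/2)_+$, we can choose such a $\beta_*$ with $\zeta(d+\gamma\beta_*)>d$. For $\gamma<2$, take $\beta_*$ close to $d/(2-\gamma)$. For $\gamma\ge2$, take it large.

Set $H=L^\zeta$, $\delta=H^{-\beta_*}$, $q=0$ and $k=0$. With probability at least $1-\exp(-L^c)$, Vol$(\beta_*)$ holds at every vertex of $[-L,L]^D$, in both orientations.

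Suppose that a highest point $x$ of a minimal set $S$ has $p\cdot x>r+H$. Then $S\cap(x+W)\subset\Lambda$, so $S$ is stable in $x+W$. This intersection lies in a slab of thickness $H$ inside $[-L,L]^D$. Therefore
$$CHL^d\ge H^D|B_\delta|/\lambda\ge cH^{1+d+\gamma\beta_*}/\lambda,$$
which is false for large $L$. The same argument applies to a lowest point of the complement of $S$. This proves Theorem 1. ∎

## 4. Proof of Corollary 3

Under (ND), choose $a<a''<a'$ with $\mathbb P(t_e\ge a')>p_c$. Call $e$ *heavy* if $t_e\ge a'$ and *light* if $t_e\le a''$. Both events have positive probability.

**Lemma 9.** Consider a cylinder, in any position, whose base is a $d$-dimensional cube of side $L$ and whose height $H$ satisfies $C\le H\le cL$. With probability at least $1-\exp(-cL^d/H)$, every edge set separating its bottom and top unit layers contains at least $cL^d$ heavy edges.

*Proof.* The surface tension of the weights $1_{\{e\text{ heavy}\}}$ is positive and convex, hence bounded below on the sphere. A separating set becomes a cut for $\tau(A,H/2)$ after adding $O(HL^{d-1})$ edges along the sides. By [RT], the minimal number of heavy edges therefore has mean at least $cL^d$. Apply the bounded-differences inequality to the $O(HL^d)$ edges of the cylinder. ∎

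Minimal sets have $O(L^d)$ boundary edges touching $\Lambda$, so (1) gives $\operatorname{Var}\tau_L\le CL^d$.

For the lower bound we follow [NP, DG]. Take $(5-D)_+/4<\zeta<1$. Choose a minimal set, and let $\pi_e$ be the probability that $e$ is a heavy edge of its boundary. By Theorem 1 and Lemma 9, $\sum\pi_e\ge cL^d$, where the sum is over the $O(L^{d+\zeta})$ edges of the box in the slab $\{|p\cdot x|\le L^\zeta+1\}$.

If $e$ is a heavy boundary edge, lowering $t_e$ lowers $\tau_L$ by exactly the same amount. So the nondecreasing function $f_e(s)=\mathbb E[\tau_L\mid t_e=s]$ satisfies $f_e(a')-f_e(a'')\ge(a'-a'')\pi_e$. Orthogonality and the Cauchy–Schwarz inequality give
$$\operatorname{Var}\tau_L\ge\sum_e\operatorname{Var}f_e(t_e)\ge c\sum_e\pi_e^2\ge cL^{d-\zeta}.\qquad∎$$

## 5. Proof of Theorem 2

If many nearby hyperplanes have flat minimal surfaces, these surfaces form a cheap tent above one of them. We show that such a near-tie is unlikely.

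Fix a small constant $\eta>0$. Constants $c,C$ below do not depend on it. Put
$$H=\eta^2L^{(4-d)/5},\qquad\Delta=\eta^{-2}H^2L^{d-2}.$$
Represent the random hyperplane by $g(x)=w\cdot x-r$, with $(w,r)$ uniform in
$$\mathcal A=\{1\le|w|\le2,\ |r|\le|w|L/10\}.$$
This gives the law in the theorem. Let $\mathcal G\subset\mathcal A$ be the random set of those $g$ that have a minimal set $S_g$ with
$$|S_g\,\triangle\,\{g\le0\}|\le\eta^2HL^d.$$
We prove that $\limsup_L\mathbb P(g\in\mathcal G)\le C\eta$. This is the theorem with $s=\eta^4$.

**Step 1: convexity in the slope.** Let $F(w)$ be the minimum of $\sum t_e|\nabla_eu|$, summed over edges touching $\Lambda$, among functions equal to $w\cdot x$ outside $\Lambda$. The function $F$ is convex and $CL^D$-Lipschitz.

Linear programming duality gives a flow $\sigma_w$ that is divergence-free in $\Lambda$ and satisfies $|\sigma_w|\le t$. Its total vector $J_w=\sum_{(x,x+e_i)}\sigma_w(x,x+e_i)e_i$ satisfies $J_w\cdot w=F(w)$, and $J_w\cdot w'\le F(w')$ for all $w'$. Put
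$$\operatorname{def}_w(S)=\sum_{e\in\partial S}(t_e-\sigma_w(e)).$$
Every term is nonnegative, and $\mathcal E(S)-\operatorname{def}_w(S)$ depends only on $S\setminus\Lambda$. Write $\operatorname{def}_w(g')$ for the common value on the minimal sets for $g'$. The coarea formula, applied to the minimizer for $F(w')$, gives
$$\int\operatorname{def}_w(w'\cdot x-r')\,dr'\le F(w')-J_w\cdot w'\le F(w')+F(2w-w')-2F(w).$$

Let $\phi_1,\dots,\phi_{2D}$ be the affine functions $H(\pm x_i/L-1)$. For a convex $K$-Lipschitz function on $\mathbb R$, the second difference with step $s$ has integral at most $2Ks^2$. Since $|\mathcal A|\asymp L$, for each $j$ and each $s\in[0,1]$,
$$\frac1{|\mathcal A|}\int_{\mathcal A}\operatorname{def}_w(g+s\phi_j)\,dg\le CH^2L^{d-2}=C\eta^2\Delta.\tag{14}$$

**Step 2: the tent.** Fix the weights. By (14) and Markov's inequality, all but a fraction $C\eta$ of $g\in\mathcal A$ satisfy, for every $j$,
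$$\big|\{s\in[0,1]:\operatorname{def}_w(g+s\phi_j)>\Delta\}\big|<\eta.$$

Next, divide each line $s\mapsto g+s\phi_j$ into unit intervals. In each interval, discard the last portion of $\mathcal G$ of measure $2\eta$, or all of it if there is less. By Fubini's theorem this removes a fraction at most $C\eta$ of $\mathcal A$. Every remaining $g\in\mathcal G$ satisfies
$$\big|\{s\in[\eta,1]:g+s\phi_j\in\mathcal G\}\big|\ge\eta.$$

So for all $g\in\mathcal G$ outside a fraction $C\eta$ of $\mathcal A$, there are $g_j=g+s_j\phi_j\in\mathcal G$ with $s_j\in[\eta,1]$ and $\operatorname{def}_w(g_j)\le\Delta$. Put
$$S'=S_g\cup\bigcap_jS_{g_j}.$$
At every point outside $\Lambda$ some $\phi_j$ is positive, so $S'=S_g$ there. Every oriented edge of $\partial S'$ belongs to $\partial S_g$ or to some $\partial S_{g_j}$. Hence
$$\mathcal E(S')\le\mathcal E(S_g)+2D\Delta.\tag{15}$$

Let $z=g/|w|$. Let $\mathcal R$ be the set of edges inside $\Lambda\cap\{\eta H/8\le z\le3H\}$, so that $|\mathcal R|\le CHL^d$.

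Some unit layer between heights $1$ and $\eta H/8$ contains at most $C\eta L^d$ points of $S_g$. Removing all of $S_g$ from that layer upwards cannot lower the energy. So $\partial S_g$ has at most $C\eta L^d$ edges in $\mathcal R$.

Inside $[-L/2,L/2]^D$, the set $S'$ contains $\{z\le\eta H/4\}$ and avoids $\{z>2H\}$, apart from $C\eta^2HL^d$ exceptional points. Choose two unit layers at integer heights, one within $[\eta H/8,\eta H/4]$ and one within $(2H,3H]$, each with at most $C\eta L^d$ exceptional points. Together with the edges at those points, $\partial S'$ separates the two layers in a central cylinder of side $cL$. Apply Lemma 9 with a union bound over the layers. For small $\eta$, outside an event of probability $o(1)$, $\partial S'$ has at least $cL^d$ heavy edges in $\mathcal R$.

For fixed $g$, let $\mathcal B_g$ be the event that

1. some minimal set has at most $C\eta L^d$ boundary edges in $\mathcal R$; and
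2. some set with the same boundary condition, and with energy within $2D\Delta$ of the minimum, has at least $cL^d$ heavy boundary edges in $\mathcal R$.

We have shown that
$$\mathbb P(g\in\mathcal G)\le C\eta+\sup_g\mathbb P(\mathcal B_g)+o(1).\tag{16}$$

**Step 3: near-ties are unlikely.** We use a perturbation that is small in total variation, in the spirit of [C]. Fix $g$, write $\tau(t)$ for the minimal energy, and set
$$K=\lceil1/\eta\rceil,\qquad\varrho=\frac{\Delta}{\eta L^d}=\eta^{-3}H^2L^{-2}.$$
Then $\varrho\to0$ and $\varrho L^d=\eta L^{(3d-2)/5}\to\infty$.

Let $t^{(0)}=t$. To obtain $t^{(i+1)}$ from $t^{(i)}$, replace each heavy weight in $\mathcal R$, independently with probability $\varrho$, by an independent weight conditioned to be light. For $i\le K$, the law of each weight in $\mathcal R$ has density $1+O(K\varrho)$ with respect to the original law. By Pinsker's inequality,
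$$d_{\rm TV}(t^{(i)},t)\le CK\varrho\sqrt{HL^d}\le C\eta^{-4}H^{5/2}L^{d/2-2}=C\eta.\tag{17}$$

Let $i<j\le K$. Suppose $t^{(i)}\in\mathcal B_g$. By time $j$, each heavy boundary edge in $\mathcal R$ of the set in item 2 has been replaced with probability at least $(j-i)\varrho/2$. So with conditional probability $1-o(1)$,
$$\tau(t^{(j)})\le\tau(t^{(i)})+2D\Delta-c(j-i)\varrho L^d.$$

Suppose instead that $t^{(j)}\in\mathcal B_g$. Given $t^{(j)}$, the edges of $\mathcal R$ were changed between times $i$ and $j$ independently, each with probability at most $C(j-i)\varrho$. Using the set in item 1, with conditional probability $1-o(1)$,
$$\tau(t^{(i)})\le\tau(t^{(j)})+C\eta(j-i)\varrho L^d.$$

Since $\Delta=\eta\varrho L^d$, these two inequalities are incompatible for small $\eta$. Thus any two of the events $\{t^{(i)}\in\mathcal B_g\}$ intersect with probability $o(1)$, uniformly in $g$. By (17),
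$$K\big(\mathbb P(\mathcal B_g)-C\eta\big)\le1+o(1).$$
Hence $\mathbb P(\mathcal B_g)\le C\eta+o(1)$, and (16) completes the proof. ∎
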